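\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ent}{\mathcal{E}}
\newcommand{\arrows}[1]{\stackrel{#1}{\rightarrow}}
\newcommand{\Blow}[3]{\mathrm{B}\big(#2 \arrows{#1} #3; t\big)}

\begin{document}

\title{The growth rate of blowup Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that every $r$-colouring of the edges of $G$ has a monochromatic
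copy of $H$. We show that every $r$-colouring of the blowup $G[n]$ has a
monochromatic canonical copy of $H[t]$ once $n \geq a\,r^{Ce(H)t}$, where
$C$ is an absolute constant and $a$ does not depend on $t$. The dependence
on $r$ is optimal for every $H$, and was previously known only for
triangle-free graphs. A geometric colouring shows that the factor $e(H)$ is
also of the right order for cliques when there are enough colours. The upper
bound follows from a sharp form of Nikiforov's theorem: a large graph in
which $H$ has density $\gamma$ contains a blowup of $H$ with classes of size
$\Omega_H(\log n/\log(1/\gamma))$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Given graphs $G$ and $H$, the notation $G \arrows{r} H$ means that, however
the edges of $G$ are coloured with $r$ colours, some copy of $H$ is
monochromatic. Complete bipartite graphs are among the few dense graphs whose
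Ramsey behaviour is well understood for any number of colours. A random
colouring and the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST} place the
least $n$ with $K_{n,n} \arrows{r} K_{t,t}$ between $r^{t/2}$ and
$r^{(1+o(1))t}$ as $t \to \infty$. In particular, the base of the exponential
is polynomial in $r$. We show that this remains true for blowups of an
arbitrary graph.

The blowup $G[n]$ has a class of $n$ vertices for each vertex of $G$, and a
complete bipartite graph for each edge. A copy of $H[t]$ in $G[n]$ is
\emph{canonical} if its classes lie in the classes of a copy of $H$ in $G$.
When $G \arrows{r} H$, Souza~\cite{Souza} defined the \emph{blowup Ramsey
number} $\Blow{r}{G}{H}$ as the least $n$ for which every $r$-colouring of
$G[n]$ has a monochromatic canonical $H[t]$. He proved that, for large $t$,
\begin{equation}
\label{eq:souza}
  r^{e(H)t/v(H)} \leq \Blow{r}{G}{H} \leq c(G,H,r)^t.
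\end{equation}
Fox, Luo and Wigderson~\cite{FLW} improved the upper bound to $a\,b^t$, where
only $a$ depends on $G$, and Gir\~ao and Hancock~\cite{GH} showed that this
dependence cannot be removed, even for $H = K_3$.

What remains is the size of $b$. The proof in~\cite{FLW} gives
$\log b = (r+\varepsilon)^{e(H)-1}\log r$ for any $\varepsilon > 0$. Combined
with the same regularity argument, a recent theorem of Fox, Wigderson and
Zhou~\cite{FWZ} gives $\log b \leq r^{e(H)/2+o(1)}$ as $r \to \infty$, and one
of Gir\~ao, Hunter and Wigderson~\cite{GHW} gives $\log b = O_H(\log r)$ when
$H$ is triangle-free. Our main result has no restriction on $H$.

\begin{theorem}
\label{thm:upper}
There is an absolute constant $C$ with the following property. If $r \geq 2$,
$e(H) \geq 1$ and $G \arrows{r} H$, then there is $a = a(G,H,r)$ such that,
for all $t$,
\[
  \Blow{r}{G}{H} \leq a\, r^{C e(H) t}.
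\]
\end{theorem}

Together with~\eqref{eq:souza}, this shows that the best value of $\log b$ is
$\Theta_H(\log r)$. Taking $G$ to be complete, we also find that the
$r$-colour Ramsey number of $H[t]$ is $r^{O(e(H)t)}$ for large $t$. The case
$H = K_3$ of this was conjectured in~\cite{GHW}.

For $H = K_k$, the exponent in the lower bound of~\eqref{eq:souza} is linear
in $k$, while that of Theorem~\ref{thm:upper} is quadratic. With enough
colours, it is the upper bound that has the right order.

\begin{theorem}
\label{thm:lower}
There is an absolute constant $c > 0$ such that, if $k \geq 2$, $r \geq k^5$
and $G \arrows{r} K_k$, then $\Blow{r}{G}{K_k} \geq r^{ck^2t}$ for all
sufficiently large $t$.
\end{theorem}

As in~\cite{Souza}, the upper bound rests on a theorem of
Nikiforov~\cite{Nik1,Nik2}: a large $n$-vertex graph with $\gamma n^{v(H)}$
copies of $H$ contains $H[t]$ with $t \geq c_H(\gamma)\log n$. Random graphs
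show that $c_H(\gamma) = O_H(1/\log(1/\gamma))$, and this order is attained
for triangle-free $H$~\cite{GHW}. In general, successive
improvements~\cite{RS,FLW,FWZ} have reached
$c_H(\gamma) \geq \gamma^{1/2+o(1)}$. Mubayi's recent extension to
hypergraphs~\cite{Mubayi} also has a polynomial dependence on $\gamma$. We
determine the order of $c_H(\gamma)$ for every $H$. In a subgraph of $H[n]$,
we call a copy of $H$ or of $H[t]$ canonical if its $i$th class lies in the
$i$th class of $H[n]$ for every $i$.

\begin{theorem}
\label{thm:nikiforov}
Let $H$ be a graph with $h$ vertices and at least one edge, and let
$0 < \gamma \leq 1/2$. A subgraph of $H[n]$ with at least $\gamma n^h$
canonical copies of $H$ contains a canonical $H[t]$ in each of the following
cases.
\begin{enumerate}
  \item $t \leq c_H \dfrac{\log n}{\log(1/\gamma)}$ and
    $\gamma \geq e^{-c_H\sqrt{\log n}}$, where $c_H > 0$ depends only on $H$.
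  \item $t \leq c\, \dfrac{\log n}{\log(1/\gamma) + e(H)}$ and
    $n \geq n_0(H,\gamma)$, where $c > 0$ is an absolute constant.
\end{enumerate}
\end{theorem}

The usual non-partite statement follows by taking a random partition. When
$\gamma \leq 2^{-e(H)}$, part~(ii) is sharp up to the value of $c$, as one
sees by making a single pair of classes random. The bound in part~(i) was
conjectured in~\cite{GHW} for all $n$ and $\gamma$. We do not reach the
remaining range $\gamma < e^{-c_H\sqrt{\log n}}$; see Section~\ref{sec:conj}.

Following Fox, Wigderson and Zhou~\cite{FWZ}, we build the blowup one vertex
at a time, and after each step we pass to subsets that optimise a trade-off
between size and density. The new point is the choice of the next vertex. We
weight neighbourhoods by the two-dimensional marginals of a uniformly random
copy of $H$. Optimality bounds the weighted codegrees from above, and a
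positivity argument in the style of Kelley and Meka~\cite{KM,KLM} turns this
into a bound from below.

We deduce Theorem~\ref{thm:upper} in Section~\ref{sec:upper} and prove
Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. The two parts of
Theorem~\ref{thm:nikiforov} are proved in Sections~\ref{sec:boxes}
and~\ref{sec:absolute}, with one lemma left to Appendix~\ref{sec:appendix}.
Section~\ref{sec:conj} collects some open problems. All logarithms are
natural.

\section{Upper Bound}
\label{sec:upper}

The passage from Theorem~\ref{thm:nikiforov} to Theorem~\ref{thm:upper} is the
argument of Fox, Luo and Wigderson. A pair $(X,Y)$ is
$\varepsilon$-\emph{regular} in a graph if, whenever $X' \subseteq X$ and
$Y' \subseteq Y$ satisfy $|X'| \geq \varepsilon|X|$ and
$|Y'| \geq \varepsilon|Y|$, the densities of $(X',Y')$ and $(X,Y)$ differ by
less than $\varepsilon$. We use the following consequence of the regularity
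lemma of Duke, Lefmann and R\"odl~\cite{DLR}, in the coloured form stated
in~\cite[Lemma~1]{FLW}.

\begin{lemma}
\label{lem:regularity}
For all $m$, $r$ and $\varepsilon > 0$ there is $\beta > 0$ such that every
$r$-coloured $m$-partite graph with classes $V_1, \dotsc, V_m$ has subsets
$U_i \subseteq V_i$ with $|U_i| \geq \beta|V_i|$, for which every pair
$(U_i,U_j)$ is $\varepsilon$-regular in every colour.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\gamma = r^{-e(H)}/2$ and $\varepsilon = \gamma/e(H)$. Apply
Lemma~\ref{lem:regularity} to an $r$-colouring of $G[n]$, and give each edge
$ij$ of $G$ a most frequent colour of $(U_i,U_j)$. Some copy of $H$ in $G$ is
monochromatic, say red. By the counting lemma (see~\cite[Lemma~3]{FLW}), the
red canonical copies of $H$ have density at least
$r^{-e(H)} - \varepsilon e(H) = \gamma$ in the corresponding sets $U_i$. By
averaging, the same holds for some subsets of size exactly
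$\lceil \beta n \rceil$.

Since $\log(1/\gamma) + e(H) \leq 4e(H)\log r$,
Theorem~\ref{thm:nikiforov}(ii) provides a red canonical $H[t]$ as soon as
$\beta n \geq \max\{n_0(H,\gamma),\, r^{4e(H)t/c}\}$.
\end{proof}

\section{Lower Bound}
\label{sec:lower}

Our colouring overlays independent copies of one graph and gives the last
colour to the uncovered edges, as in the work of Alon and R\"odl~\cite{AR} and
Sawin~\cite{Sawin}. Random geometric graphs were used for Ramsey lower bounds
by Ma, Shen and Xie~\cite{MSX}, and in such an overlay by Campos and
Pohoata~\cite{CP}. We join vectors with a negative inner product, which forces
one class of any large clique blowup to be clustered.

We need two Gaussian estimates. The first is the Chernoff bound
$\Prob(\chi^2_m \geq 4m) \leq e^{-m/2}$. The second
is~\cite[Theorem~II.13]{DS}: if $t \leq m$, then the singular values of a
$t \times m$ standard Gaussian matrix all lie within $\sqrt{t} + x$ of
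$\sqrt{m}$, except with probability at most $2e^{-x^2/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\lambda = \sqrt{(\log r)/18}$. If $\lambda < 8$, then $k$ is bounded
and~\eqref{eq:souza} suffices, so assume that $\lambda \geq 8$. Set
\[
  m = \big\lfloor ((k-1)\lambda t/4)^2 \big\rfloor \geq t^2
  \qquad\text{and}\qquad
  N = \lfloor e^{m/(4t)} \rfloor.
\]
For $a \in [N]$ and $i \in [r-1]$, let $\xi_{a,i}$ be independent standard
Gaussian vectors in $\mathbb{R}^m$. Give the edge $ab$ the least colour $i$
with $\langle \xi_{a,i},\xi_{b,i} \rangle \leq -\lambda\sqrt{m}$, and the
colour $r$ if there is none. We show that, with high probability as
$t \to \infty$, there is no monochromatic $K_k[t]$. This is enough, since
$G[n] \subseteq K_N$ for $n \leq N/v(G)$, and
$\log N \geq k^2 t(\log r)/5000$ for large $t$.

Suppose that $U_1, \dotsc, U_k$ span a $K_k[t]$ of colour $i < r$, and write
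$Y_j = \sum_{a \in U_j} \xi_{a,i}$. Then
\[
  0 \leq |Y_1 + \dotsb + Y_k|^2
    \leq \sum_j |Y_j|^2 - k(k-1)t^2\lambda\sqrt{m},
\]
so $|Y_j|^2 \geq (k-1)t^2\lambda\sqrt{m} \geq 4tm$ for some $j$. For a fixed
$t$-set, $|Y_j|^2/t$ has distribution $\chi^2_m$. Hence such a blowup exists
with probability at most $rN^te^{-m/2} = o(1)$.

For the last colour, fix $i$ and disjoint $t$-sets $U$ and $U'$. Except with
probability $2e^{-m/32}$, the matrix $X$ with rows $\xi_{a,i}/\sqrt{m}$, for
$a \in U$, has all its singular values in $[1/2,3/2]$. Fix such an $X$ and let
$b \in U'$. Then $X\xi_{b,i}$ is distributed as $\zeta/2 + \zeta'$, where
$\zeta$ and $\zeta'$ are independent centred Gaussian vectors, $\zeta$ is
standard, and $\zeta'$ has covariance at most $2I$.

Except with probability $e^{-t/2}$, we have $|\zeta'|^2 \leq 8t$, and so at
least $t/2$ coordinates of $\zeta'$ are at most $4$. Given $\zeta'$, each of
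these coordinates of $\zeta/2 + \zeta'$ is at most $-\lambda$, independently,
with probability at least
\[
  q = \Prob(\zeta_1 \leq -3\lambda) \geq e^{-9\lambda^2} = r^{-1/2}.
\]
The vectors $\xi_{b,i}$ are independent and $q < 1/32$. So, for large $t$, the
probability that $\langle \xi_{a,i},\xi_{b,i} \rangle > -\lambda\sqrt{m}$ for
all $a \in U$ and $b \in U'$ is at most
\[
  2e^{-m/32} + \big(2e^{-qt/2}\big)^t \leq e^{-qt^2/3}.
\]
As $r \geq k^5$, the expected number of copies of $K_{t,t}$ of colour $r$ is
at most
\[
  N^{2t}e^{-(r-1)qt^2/3}
  \leq \exp\Big( \frac{k^2t^2\log r}{576} - \frac{\sqrt{r}\,t^2}{6} \Big)
  = o(1). \qedhere
\]
\end{proof}

\section{Extremal Boxes}
\label{sec:boxes}

In this section we set up the proof of Theorem~\ref{thm:nikiforov} and prove
part~(i). Let $V(H) = [h]$, and let $\Gamma \subseteq H[n]$ have classes
$V_1, \dotsc, V_h$ and at least $\gamma n^h$ canonical copies of $H$. Put
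\[
  L = \log(1/\gamma) + e(H) \geq 1
  \qquad\text{and}\qquad
  \eta = \frac{6L}{\log n}.
\]
In both parts we may assume that $\eta \leq 1/(2h)$.

A \emph{box} is a product $A = A_1 \times \dotsb \times A_h$ of nonempty sets
$A_i \subseteq V_i$. Let $d(A)$ be the proportion of its elements that are
copies of $H$, and define
\[
  \Phi(A) = \log\frac{1}{d(A)}
    + \frac{1}{h}\log\bigg( \frac{1}{h}\sum_{i=1}^h
      \Big(\frac{n}{|A_i|}\Big)^{h\eta} \bigg).
\]
We call $A$ \emph{extremal} if $\Phi(A) \leq 2L$ and $\Phi(S) \geq \Phi(A)$
for every box $S \subseteq A$. The second term of $\Phi(A)$ is nonnegative,
and is at least $\eta\log(n/|A_i|) - 1$. So an extremal box has
$d(A) \geq e^{-2L}$ and $|A_i| \geq ne^{-3L/\eta} = \sqrt{n}$.

For $x \in A_v$, obtain $A(x)$ from $A$ by deleting $x$ from $A_v$ and, for
each $j \sim_H v$, deleting the non-neighbours of $x$ from $A_j$. The cost of
choosing a vertex in class $v$ is
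\[
  \delta_v(A) = \min\{ \Phi(S) - \Phi(A) :
    x \in A_v \text{ and } S \subseteq A(x) \text{ is a box} \}.
\]

\begin{lemma}
\label{lem:iteration}
Let $t \geq h$. If $\sum_v \delta_v(A) \leq L/(8t)$ for every extremal box
$A$, then $\Gamma$ contains a canonical $H[t]$.
\end{lemma}

\begin{proof}
Start from a box that minimises $\Phi$. It has $\Phi \leq L$, so it is
extremal. Choose $4ht$ independent uniform elements of $[h]$. For each of them
in turn, say $v$, select a vertex $x$ and a box $S$ attaining $\delta_v(A)$,
and replace the current box $A$ by $S$. The new box is extremal unless
$\Phi(S) > 2L$, in which case we stop.

The increments of $\Phi$ are nonnegative, and their expected sum is at most
$L/2$. So we stop with probability at most $1/2$. By Chebyshev's inequality,
the probability that some $v$ occurs fewer than $t$ times is at most
$4h/(9t) < 1/2$. Hence some outcome selects at least $t$ vertices in each
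class. They are distinct, and any two of them in adjacent classes are adjacent
in $\Gamma$.
\end{proof}

From now on, $A$ is an extremal box. Unless we say otherwise, expectations and
norms $\|\cdot\|_k$ refer to independent uniform elements of the sets $A_i$.
Let $\mu$ be the uniform distribution on the copies of $H$ in $A$. Write $W$
for its density with respect to the uniform distribution on $A$, and $W_i$ and
$W_{ij}$ for the densities of its marginals on $A_i$ and $A_i \times A_j$. All
of these are at most $e^{2L}$. Note that if $i \sim_H j$ and
$W_{ij}(x,y) > 0$, then $xy$ is an edge of $\Gamma$.

Define weights $\omega_i = |A_i|^{-h\eta}/\sum_j |A_j|^{-h\eta}$. For a
function $f \geq 0$, let
\[
  \ent(f) = \int_0^\infty \Prob(f > \lambda)
    \log\frac{1}{\Prob(f > \lambda)}\,d\lambda.
\]
Applying $p\log(1/p) \leq p\log(1/q) + q$ with $q = (1+\lambda)^{-2}$, we get
\begin{equation}
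\label{eq:ent}
  \ent(f) \leq 2\,\E f\log(1+f) + 1.
\end{equation}
The next lemma applies with $\delta = 0$ to any nonnegative functions, since
$A$ is extremal. Only its first part is needed in this section.

\begin{lemma}
\label{lem:spread}
Let $f_i \colon A_i \to [0,\infty)$ for $i \in [h]$, and suppose that
$\Phi(S) \geq \Phi(A) + \delta$ for every box $S$ on which $\prod_i f_i$ is
positive. Then $e^{\delta}\,\E_\mu \prod_i f_i$ is at most each of
\begin{enumerate}
  \item $\prod_i (\E f_i)^{1-\eta}\|f_i\|_\infty^{\eta}$, and
  \item $\prod_i \E f_i
    + \eta\sum_i \omega_i\,\ent(f_i)\prod_{j \neq i}\E f_j
    + 2h\eta^2\prod_i \|f_i\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be such a box, with $|S_i| = p_i|A_i|$, and let $p = \min_i p_i$. By
the definition of $\Phi$,
\[
  e^{\delta}\mu(S) \leq F(\eta)\prod_i p_i,
  \qquad\text{where}\qquad
  F(z) = \Big( \sum_i \omega_i p_i^{-hz} \Big)^{1/h}.
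\]
First, $F(\eta) \leq \prod_i p_i^{-\eta}$. Second, $F(0) = 1$,
$F'(0) = \sum_i \omega_i\log(1/p_i)$ and $F''(z) \leq hp^{-z}\log^2(1/p)$ for
$z \geq 0$. Since $\prod_i p_i \leq p$ and $\eta \leq 1/2$, Taylor's theorem
gives
\[
  F(\eta)\prod_i p_i
  \leq \Big( 1 + \eta\sum_i \omega_i\log(1/p_i) \Big)\prod_i p_i + 2h\eta^2.
\]
Now take $S_i = \{f_i > \lambda_i\}$ and integrate each bound over
$0 \leq \lambda_i < \|f_i\|_\infty$. The second gives~(ii). The first
gives~(i), by the concavity of $z \mapsto z^{1-\eta}$.
\end{proof}

We record two special cases of part~(i). Taking $f_j = 1 - \one_{\{y\}}$ and
all other functions equal to $1$, and using
$(1-p)^{1-\eta} \leq 1 - (1-\eta)p$, we get
\begin{equation}
\label{eq:mindeg}
  W_j(y) \geq 1 - \eta \qquad\text{for all } y \in A_j.
\end{equation}
Next, for any $u \colon A_i \to [0,\infty)$ and $\lambda \geq 0$, we have
\begin{equation}
\label{eq:tail}
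  \Prob_y\Big( \E_x W_{ij}(x,y)u(x)
    > e^{\eta\lambda}(\E u)^{1-\eta}\|u\|_\infty^{\eta} \Big)
  \leq e^{-\lambda},
\end{equation}
as we see by taking $f_i = u$ and letting $f_j$ be the indicator of this
event.

The estimate~\eqref{eq:tail} controls only upper tails. To control lower
tails, we use the following observation, which is central to the method of
Kelley and Meka~\cite{KM}. For its use in graphs, see Kelley, Lovett and
Meka~\cite{KLM} and Filmus, Hatami, Hosseini and Kelman~\cite{FHHK}.

\begin{lemma}
\label{lem:gram}
Let $\phi$ and $\psi$ be independent, finitely supported random vectors in a
Euclidean space, and let $\phi'$ and $\psi'$ be independent copies of them.
For every integer $k \geq 1$,
\[
  \E\langle \phi,\phi' \rangle^k \geq 0
  \qquad\text{and}\qquad
  \big( \E\langle \phi,\psi \rangle^k \big)^2
    \leq \E\langle \phi,\phi' \rangle^k \cdot \E\langle \psi,\psi' \rangle^k.
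\]
\end{lemma}

\begin{proof}
We have $\E\langle \phi,\psi \rangle^k
= \langle \E\phi^{\otimes k}, \E\psi^{\otimes k} \rangle$. Apply the
Cauchy--Schwarz inequality.
\end{proof}

Fix $v \in [h]$. Given indices $j_1, \dotsc, j_m \neq v$, not necessarily
distinct, and independent uniform vertices $y_i \in A_{j_i}$, consider the
weighted codegree
\[
  P_m = \E_{x \in A_v} \prod_{i=1}^m W_{vj_i}(x,y_i).
\]
Write $z_+ = \max\{z,0\}$, and let $C_m$ and $c_m$ denote positive constants
that depend only on $m$.

\begin{proposition}
\label{prop:codegree}
For every $k \geq 1$, we have $\|(1-P_m)_+\|_k \leq C_m\eta(L+k)$.
\end{proposition}

\begin{proof}
We first bound the upper tail. Condition on $y_1, \dotsc, y_{m-1}$ and
apply~\eqref{eq:tail} to the product $u$ of the first $m-1$ factors. This
shows that $P_m \leq e^{\eta\lambda + 2\eta L(m-1)}\max\{1,P_{m-1}\}$, except
with probability $e^{-\lambda}$, where $P_0 = 1$. Hence
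$Y = (\log P_m)_+/\eta$ satisfies
$\Prob(Y > m^2L + m\lambda) \leq me^{-\lambda}$. Since
$(P_m-1)_+ \leq \eta Ye^{\eta Y}$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:uppertail}
  \|(P_m-1)_+\|_k \leq C_m\eta(L+k)
  \qquad\text{whenever } \eta(L+k) \leq c_m.
\end{equation}

We now use induction on $m$, the case $m = 1$ being~\eqref{eq:mindeg}. We may
assume that $k$ is an even integer. As $(1-P_m)_+ \leq 1$, we may also assume
that $\eta(L+k)$ is small in terms of $m$. Consider the random vectors
\[
  \phi = W_{vj_m}(\cdot,y_m) - P_1
  \qquad\text{and}\qquad
  \psi = \prod_{i<m} W_{vj_i}(\cdot,y_i) - P_{m-1}
\]
in $L^2(A_v)$, where $P_1 = W_{j_m}(y_m)$. They are independent, and
$\langle \phi,\psi \rangle = P_m - P_1P_{m-1}$. For $a,b \geq 0$ we have
$1 - ab \leq (1-a)_+ + (1-b)_+$, and so
\[
  \langle \psi,\psi' \rangle = P_{2m-2} - P_{m-1}P'_{m-1}
  \leq (P_{2m-2}-1)_+ + (1-P_{m-1})_+ + (1-P'_{m-1})_+.
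\]
Here $P'_{m-1}$ is an independent copy of $P_{m-1}$, and $P_{2m-2}$ uses the
vertices of both. By Lemma~\ref{lem:gram}, the $(k+1)$st moment of
$\langle \psi,\psi' \rangle$ is nonnegative. As $k+1$ is odd,
\eqref{eq:uppertail} and the induction hypothesis give
\[
  \|\langle \psi,\psi' \rangle\|_k
  \leq \|\langle \psi,\psi' \rangle\|_{k+1}
  \leq 2\|\langle \psi,\psi' \rangle_+\|_{k+1}
  \leq C_m\eta(L+k).
\]
The same bound holds for $\langle \phi,\phi' \rangle$, and hence for
$\langle \phi,\psi \rangle$, by Lemma~\ref{lem:gram}. To finish, note that
$1 - P_m \leq (1-P_1)_+ + (1-P_{m-1})_+ + |\langle \phi,\psi \rangle|$.
\end{proof}

To bound $\delta_v(A)$, we associate with each $x \in A_v$ the functions
\begin{equation}
\label{eq:test}
  f_v^x = 1 - \one_{\{x\}}, \qquad
  f_j^x = W_{vj}(x,\cdot) \text{ for } j \sim_H v, \qquad
  f_j^x = 1 \text{ otherwise}.
\end{equation}
Their product vanishes outside $A(x)$, so Lemma~\ref{lem:spread} applies to
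them with any finite $\delta \leq \delta_v(A)$. Observe that
$\E f_j^x = W_v(x)$ for $j \sim_H v$. If we set
$P(y) = \E_x \prod_{j \sim_H v} W_{vj}(x,y_j)$ for $y \in A$, then
\begin{equation}
\label{eq:average}
  \E_x \E_\mu \prod_i f_i^x \geq \E_\mu P - e^{2hL}/\sqrt{n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:nikiforov}(i)]
Implicit constants in this proof depend only on $H$. We have
$L = O(\log(1/\gamma))$, so we can make $\eta L = 6L^2/\log n$ as small as we
wish by choosing $c_H$ small. With $k = \lceil L \rceil$,
Proposition~\ref{prop:codegree} gives
\[
  \E_\mu (1-P)_+ \leq \big( \E_\mu (1-P)_+^k \big)^{1/k}
  \leq e^{2L/k}\|(1-P)_+\|_k = O(\eta L).
\]
Also, $e^{2hL}/\sqrt{n} \leq e^{-2L/\eta} \leq \eta$. By~\eqref{eq:tail} with
$u = 1$, we have $\E\max\{1,W_v\}^h \leq (1-h\eta)^{-1}$. Averaging
Lemma~\ref{lem:spread}(i) over $x$ and using~\eqref{eq:average}, we obtain
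\[
  e^{\delta_v(A)}\big( 1 - O(\eta L) \big)
  \leq e^{2h\eta L}(1-h\eta)^{-1}.
\]
Thus $\delta_v(A) = O(\eta L)$ for every $v$ and every extremal $A$.
Lemma~\ref{lem:iteration} now provides a canonical $H[t]$ with
$t = \Omega(1/\eta) = \Omega(\log n/\log(1/\gamma))$.
\end{proof}

\section{The Absolute Constant}
\label{sec:absolute}

We now prove Theorem~\ref{thm:nikiforov}(ii), keeping the notation of
Section~\ref{sec:boxes}. Here $H$ and $\gamma$ are fixed and $n \to \infty$,
so $\eta \to 0$. The letter $C$ denotes an absolute constant that may change
from line to line. Constants in $O(\cdot)$ may depend on anything that stays
fixed as $n \to \infty$, but not on $\Gamma$ or $A$. Note that
$\omega_i \geq e^{-3hL}/h$.

Let $M_{ij} = W_{ij} - 1$, and write $M_{ij}f(y) = \E_x M_{ij}(x,y)f(x)$ for a
function $f$ on $A_i$. We measure the information carried by the pair $ij$ by
\[
  \ell_{ij} = \E\, W_{ij}\log(1+W_{ij}),
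\]
which is at least $\log 2$ by Jensen's inequality. We begin with some crude
estimates.

\begin{lemma}
\label{lem:crude}
The following hold for fixed $k$ and $m$.
\begin{enumerate}
  \item If $\|f\|_\infty = O(1)$, then $\|M_{ij}f\|_k = O(\eta)$. In
    particular, $\|W_j - 1\|_k = O(\eta)$.
  \item Let $R_m = \E_x \prod_{i=1}^m M_{vj_i}(x,y_i)$, with
    $y_1, \dotsc, y_m$ as in the definition of $P_m$ and $m \geq 1$. Then
    $\|R_m\|_k = O(\eta)$ and $\|R_m\|_2 = O(\eta^{m/2})$.
  \item $\sum_{ij \in E(H)} \ell_{ij} \leq 3L + O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), we may assume that $0 \leq f \leq 1$. Since
$(\E f)^{1-\eta} \leq \E f + \eta$, it follows from~\eqref{eq:tail} that
$M_{ij}f \leq (1+\eta)e^{\eta\lambda} - 1$, except with probability
$e^{-\lambda}$. This bounds the positive part of $M_{ij}f$. The negative part
is then bounded too, as $M_{ij}f \geq -\eta - M_{ij}(1-f)$
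by~\eqref{eq:mindeg}.

The first bound in~(ii) follows from~(i) by conditioning on
$y_1, \dotsc, y_{m-1}$. For the second, write
$\E R_m^2 = \E_{x,x'} \prod_i \E_y M_{vj_i}(x,y)M_{vj_i}(x',y)$. Each factor
has $L^m$ norm $O(\eta)$ by~(i), so H\"older's inequality applies.

For~(iii), we have $\E\prod_{ij \in E(H)} W_{ij} = 1 + O(\eta)$, since~(i)
lets us replace the factors by $1$ one at a time. By Jensen's inequality,
$\E_\mu\log\big( W^{-1}\prod_{ij \in E(H)} W_{ij} \big) \leq O(\eta)$. Now use
$\ell_{ij} \leq 1 + \E_\mu\log W_{ij}$, $\log W \leq 2L$ and $e(H) \leq L$.
\end{proof}

To first order in $\eta$, density is lost only through the triangles of $H$.
For a triangle $abc$, let
$\tau_{abc} = \E\, M_{ab}(x,y)M_{ac}(x,z)M_{bc}(y,z)$. In the next bound, the
weight of each vertex is paired with the information on the opposite edge.
This is what allows us to sum over all triangles without any loss.

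\begin{proposition}
\label{prop:triangle}
For sufficiently large $n$, every triangle $abc$ of $H$ satisfies
\[
  |\tau_{abc}| \leq C\eta\,
  (\omega_a\ell_{bc} + \omega_b\ell_{ac} + \omega_c\ell_{ab}).
\]
\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:nikiforov}(ii)]
Fix $v$. Expanding the product, we can write $P = 1 + \sum_J R_J$, where $J$
runs over the nonempty sets of neighbours of $v$, and
$R_J = \E_x\prod_{j \in J} M_{vj}(x,y_j)$. We estimate $\E_\mu R_J$ using
Lemma~\ref{lem:crude}.

If $J = \{j\}$, then $\E_\mu R_J = \E(W_j-1)^2 = O(\eta^2)$. If $|J| \geq 3$,
then $|\E_\mu R_J| \leq e^{2L}\|R_J\|_2 = O(\eta^{3/2})$. If $J = \{j,l\}$ is
not an edge of $H$, fix all coordinates other than $y_j$ and $y_l$. Then $W$
becomes a product $f(y_j)f'(y_l)$ of bounded functions, so $\E_\mu R_J$ is an
average of terms $\langle M_{jv}f, M_{lv}f' \rangle = O(\eta^2)$. Finally, if
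$jl$ is an edge, then
$\E_\mu R_J = \tau_{vjl} + \E(W_v-1)^2 = \tau_{vjl} + O(\eta^2)$.

Now apply Lemma~\ref{lem:spread}(ii) to the functions in~\eqref{eq:test}, and
average over $x$. We have $\E W_v^m = 1 + O(\eta^2)$ for fixed $m$, and
$\ent(1) = 0$ and $\ent(f_v^x) \leq n^{-1/2}$. Moreover,
$\E_x\ent(f_j^x) \leq 2\ell_{vj} + 1 \leq 4\ell_{vj}$ for $j \sim_H v$,
by~\eqref{eq:ent}. Together with~\eqref{eq:average}, this gives
\[
  e^{\delta_v(A)}\Big( 1 + \sum_{vjl} \tau_{vjl} - O(\eta^{3/2}) \Big)
  \leq 1 + 4\eta\sum_{j \sim_H v} \omega_j\ell_{vj} + O(\eta^2),
\]
where the first sum is over the triangles containing $v$. Take logarithms and
sum over $v$. As $\sum_i \omega_i = 1$, Proposition~\ref{prop:triangle} and
Lemma~\ref{lem:crude}(iii) show that, for large $n$,
\[
  \sum_v \delta_v(A)
  \leq C\eta\sum_{ij \in E(H)} \ell_{ij} + O(\eta^{3/2}) \leq C\eta L.
\]
So Lemma~\ref{lem:iteration} applies with $t = \lfloor 1/(8C\eta) \rfloor$.
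\end{proof}

It remains to prove Proposition~\ref{prop:triangle}. The weights $\omega_i$
may be very unequal, and to handle this we need to know that the moments of a
Gram kernel grow at least as fast as those of a Gaussian. For the second
moment, this idea goes back to Welch~\cite{Welch}.

Consider a sequence, indexed by $n$, of finite sets $X$ and kernels
$g(y,y') = \langle \phi_y,\phi_{y'} \rangle$ on $X$. For even $k$, define
\[
  N_k = \sup_{D \geq 1}\, \limsup_{n \to \infty}\, \max_{\pi \leq D}\,
    \|g\|_{L^k(\pi \times \pi)},
\]
where $\pi$ runs over the probability distributions on $X$ whose density, with
respect to the uniform one, is at most $D$. The following lemma is proved in
Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lem:welch}
Suppose that $\|g\|_k = O(1)$ for every fixed $k$, and that
$\E f(y)f'(y')g(y,y') \to 0$ uniformly over $f,f' \colon X \to [-1,1]$. Then
$N_k \leq C\sqrt{k/K}\,N_K$ for all even $2 \leq k \leq K$.
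\end{lemma}

Take any sequence of graphs $\Gamma$ and extremal boxes with $n \to \infty$,
and fix a triangle $abc$. We pass to subsequences freely. In particular, we
may assume that all $\omega_i$ and $\ell_{ij}$ converge. Their limits are
positive, and we denote them by the same letters.

For $y \in A_b$, let $\phi_y = \eta^{-1/2}M_{ab}(\cdot,y) \in L^2(A_a)$, and
let $g(y,y') = \langle \phi_y,\phi_{y'} \rangle$. Split $A_b$ into the
boundedly many sets
\[
  S_m = \big\{ y \in A_b :
    m-1 \leq \E_x W_{ab}(x,y)\log(1+W_{ab}(x,y)) < m \big\},
\]
whose relative sizes we may assume to converge. We call $S_m$ \emph{large} if
its relative size has a positive limit.

\begin{lemma}
\label{lem:moments}
If $X = S_m$ is large, then
$N_k \leq C\big( \sqrt{mk\omega_a\omega_b} + k\omega_b \big)$ for all even
$k \geq 2$.
\end{lemma}

\begin{proof}
It is enough to prove that, for all even $k$,
\begin{equation}
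\label{eq:linear}
  N_k \leq C(m\omega_a + k\omega_b).
\end{equation}
Indeed, the hypotheses of Lemma~\ref{lem:welch} hold by
Lemma~\ref{lem:crude}(i), and we can apply it with $K$ equal to the least even
integer that is at least $\max\{k, m\omega_a/\omega_b\}$.

So take a subsequence, and distributions $\pi$ on $S_m$ whose densities on
$A_b$ are at most some constant $D$. Let $y, y_1, y_2, \dotsc$ be independent
with distribution $\pi$. We may assume that $(g(y,y_i))_{i \leq s}$ converges
in distribution to some $(X_1, \dotsc, X_s)$ for every $s$. The moments
converge as well, since they are all bounded. We must bound $\|X_1\|_k$.

Fix $s$, and put $u = \prod_{i \leq s} W_{ab}(\cdot,y_i)$ and
$\zeta = \eta^{-1}M_{ab}u$. We have
$\log(1+u) \leq \sum_i \log(1+W_{ab}(\cdot,y_i))$. So, using
Lemma~\ref{lem:crude}(i) to replace factors of $u$ by $1$, we find that with
high probability
\begin{equation}
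\label{eq:typical}
  \E_x u \leq 2 \qquad\text{and}\qquad \E_x u\log(1+u) \leq sm + 1.
\end{equation}
Also, expanding $u$ and using Lemma~\ref{lem:crude}(ii),
\[
  \zeta(y) = \eta^{-1}(W_b(y)-1) + \sum_{i \leq s} g(y,y_i) + o(1)
\]
in probability. The first term is at least $-1$, by~\eqref{eq:mindeg}.

Fix $\lambda \geq 0$ and $y_1, \dotsc, y_s$ satisfying~\eqref{eq:typical}. If
$T \subseteq A_b$ has relative size at least $e^{-\lambda}$, then
Lemma~\ref{lem:spread}(ii), with $f_a = u$ and $f_b = \one_T$, shows that the
average of $\zeta$ over $T$ is at most
$(2sm+3)\omega_a + 2\lambda\omega_b + o(1)$. Hence, for large $n$, the set on
which $\zeta > 2sm\omega_a + 4 + 2\lambda\omega_b$ has relative size less than
$e^{-\lambda}$. In the limit, we obtain
\[
  \Prob\big( X_1 + \dotsb + X_s > 2sm\omega_a + 6 + 2\lambda\omega_b \big)
  \leq De^{-\lambda}.
\]

Let $0 < \theta \leq 1/(4\omega_b)$. The variables $g(y,y_i)$ are independent
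and identically distributed given $y$. So Jensen's inequality, applied before
the limit to truncations of $e^{\theta z}$, gives
\[
  \big( \E e^{\theta X_1} \big)^s \leq \E e^{\theta(X_1 + \dotsb + X_s)}
  \leq (1+D)\,e^{\theta(2sm\omega_a + 6)}.
\]
Letting $s \to \infty$ removes the dependence on $D$, and leaves
$\E e^{\theta X_1} \leq e^{2\theta m\omega_a}$. Every moment of $X_1$ is
nonnegative by Lemma~\ref{lem:gram}, and $e^z$ dominates its Taylor
polynomials of odd degree. Therefore
$\theta^k\,\E X_1^k/k! \leq e^{2\theta m\omega_a}$. Choosing
$\theta = (4\omega_b + m\omega_a/k)^{-1}$ proves~\eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
Let $\alpha = \omega_a\ell_{bc} + \omega_b\ell_{ac} + \omega_c\ell_{ab}$. It
suffices to show that every sequence as above has a subsequence on which
$\limsup |\tau_{abc}|/\eta \leq C\alpha$. By symmetry, we may assume that
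$\ell_{bc} \leq \min\{\ell_{ab},\ell_{ac}\}$. Define vectors $\psi_z$ for
$z \in A_c$, and sets $T_{m'} \subseteq A_c$, in the same way as $\phi_y$ and
$S_m$. With $Z(y,z) = \langle \phi_y,\psi_z \rangle$, we have
\[
  \tau_{abc}/\eta = \E\, W_{bc}Z + O(\eta).
\]
The moments of $Z$ are bounded, so the sets that are not large contribute
$o(1)$.

Let $S_m$ and $T_{m'}$ be large. We have $\omega_a \leq \alpha/\ell_{bc}$,
$\omega_b \leq \alpha/\ell_{ac}$ and
$\ell_{bc} \leq \sqrt{\ell_{ab}\ell_{ac}}$. So Lemma~\ref{lem:moments} gives,
for even $k$,
\[
  \limsup \|g\|_{L^k(S_m \times S_m)}
  \leq C\alpha\sqrt{\frac{\ell_{ab}}{\ell_{ac}}}\,
    \Big( \frac{m}{\ell_{ab}} + \frac{k}{\ell_{bc}} \Big).
\]
The same holds on $T_{m'}$, with $m'$ in place of $m$ and with $b$ and $c$
exchanged. When we combine these bounds using Lemma~\ref{lem:gram}, the square
roots cancel, and for an absolute constant $C_0$ we get
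\[
  \limsup \|Z\|_{L^k(S_m \times T_{m'})}
    \leq \frac{C_0\alpha(R+k)}{\ell_{bc}},
  \qquad\text{where}\quad
  R = \ell_{bc}\Big( \frac{m}{\ell_{ab}} + \frac{m'}{\ell_{ac}} \Big).
\]

Let $(W_*,Z_*)$ be a limit in distribution of $(W_{bc},Z)$ on
$S_m \times T_{m'}$. Then $\E W_* = 1$, by Lemma~\ref{lem:crude}(i). The
variable $Y = \ell_{bc}|Z_*|/(2eC_0\alpha)$ satisfies
$\|Y\|_k \leq (R+k+1)/(2e)$ for every integer $k \geq 1$. Since
$(R+k+1)^k/k! \leq e^{R+k+1}$, it follows that $\E e^Y \leq 2e^{R+1}$.
Applying the inequality $wz \leq w\log(1+w) + e^z$ with $z = Y - R - 2$, we
get
\[
  \E\, W_*Y \leq \E\, W_*\log(1+W_*) + R + 3.
\]
Finally, we average over the pairs $(S_m,T_{m'})$, weighted by their sizes.
The first term averages to $\ell_{bc}$. The average of $m$ is at most
$\ell_{ab} + 1 \leq 3\ell_{ab}$, and similarly for $m'$, so the average of $R$
is at most $6\ell_{bc}$. As $3 \leq 5\ell_{bc}$, we conclude that
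$\limsup \E\, W_{bc}|Z| \leq 24eC_0\alpha$.
\end{proof}

\section{Conjectures and Open Problems}
\label{sec:conj}

The proof of Theorem~\ref{thm:nikiforov}(i) needs $\eta L$ to be small, since
otherwise Proposition~\ref{prop:codegree} says nothing. This is the source of
the condition $\gamma \geq e^{-c_H\sqrt{\log n}}$. It does not affect
Theorem~\ref{thm:upper}, but we have not been able to remove it. The following
part of the conjecture of Gir\~ao, Hunter and Wigderson~\cite{GHW} therefore
remains open.

\begin{conjecture}
There is $c > 0$ such that, for every $t$ and all large $n$, every $n$-vertex
graph with at least $n^{3-c/t}$ triangles contains $K_3[t]$.
\end{conjecture}

For $r \geq k^5$, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that
$\Blow{r}{G}{K_k} = r^{\Theta(k^2t)}$ for large $t$, with absolute implied
constants. For general $H$, our bounds on the coefficient of $t\log r$ in the
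logarithm are of order $e(H)$ from above and $e(H)/v(H)$ from below. The
former is not always right, as $H = K_{s,s}$ shows.

\begin{problem}
Can $e(H)$ be replaced by $\Delta(H)^2$ in Theorem~\ref{thm:upper}, where
$\Delta(H)$ is the maximum degree of $H$?
\end{problem}

The colouring in Section~\ref{sec:lower} is defined on a complete graph. No
such colouring can give a quadratic exponent when $r$ is fixed, because every
$r$-colouring of the complete graph on $r^{rkt}$ vertices has a monochromatic
$K_{kt}$. This suggests the following question.

\begin{problem}
Is there an absolute constant $C$ such that $\Blow{2}{G}{K_k} \leq 2^{Ckt}$
whenever $G \arrows{2} K_k$ and $t$ is sufficiently large?
\end{problem}

We have made no attempt to optimise our constants. In particular, for Souza's
example $\Blow{2}{K_6}{K_3}$, we do not improve the bound $(16+o(1))^t$
of~\cite{FLW}.

\appendix
\section{Proof of Lemma~\ref{lem:welch}}
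\label{sec:appendix}

We compare $\phi_y$ with a sum of independent copies of itself. Note that
$N_k$ is nondecreasing in $k$, so we may assume that $0 < N_K < \infty$. Let
\[
  \sigma = \max\{ N_k/\sqrt{k} : 2 \leq k \leq K,\ k \text{ even} \},
\]
and let $k$ now denote a value that attains this maximum. We must show that
$N_K \geq \sigma\sqrt{K}/C$. Put $s = \lfloor K/k \rfloor$ and $q = sk$, so
that $q$ is even and $K/2 < q \leq K$. Pass to a subsequence on which there
are distributions $\pi$, of bounded density, with
$\|g\|_{L^k(\pi \times \pi)} \geq \sigma\sqrt{k}/2$.

Let $y, y_1, \dotsc, y_s, y'_1, \dotsc, y'_s$ be independent with distribution
$\pi$, and let $\varepsilon_i$ and $\varepsilon'_i$ be independent uniform
signs. Set $Y = \sum_i \varepsilon_i\phi_{y_i}$ and
$Y' = \sum_i \varepsilon'_i\phi_{y'_i}$. In the expansion of
$\E\langle \phi_y,Y \rangle^q$, only terms with all exponents even survive.
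Keeping the one in which they all equal $k$, and using Jensen's inequality, we
get
\begin{equation}
\label{eq:star}
  \E\langle \phi_y,Y \rangle^q
  \geq \frac{q!}{(k!)^s}\,\E_y\big( \E_{y_1} g(y,y_1)^k \big)^s
  \geq \Big( \frac{s\sigma\sqrt{k}}{2e} \Big)^q.
\end{equation}

Next we bound $\E\langle Y,Y' \rangle^q$ from above. Let $b_0 = 1$, $b_1 = 0$
and $b_m = (\sigma\sqrt{2m})^m$ for $m \geq 2$. We claim that, for all
nonnegative integers $(m_{ij})_{i,j \leq s}$ with sum $q$,
\begin{equation}
\label{eq:grid}
  \limsup\, \Big| \E\prod_{i,j} g(y_i,y'_j)^{m_{ij}} \Big|
  \leq \prod_{i,j} b_{m_{ij}}.
\end{equation}
All moments of $g$ are bounded. So, by H\"older's inequality, truncating $g$
to $[-R,R]$ in any of the factors changes the expectation by $O(1/R)$. We may
thus truncate, and let $R \to \infty$ at the end. If we condition on all
variables except $y_i$ and $y'_j$, then the truncated factors other than the
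one indexed by $ij$ take the form $f(y_i)f'(y'_j)$, with $f$ and $f'$ bounded.
If some $m_{ij} = 1$, then~\eqref{eq:grid} follows from the second hypothesis
of the lemma.

Otherwise, we take absolute values and remove the factors one at a time. For
this we use that, for $2 \leq m \leq q$ and uniformly over nonnegative $f$ and
$f'$ bounded by a fixed constant,
\begin{equation}
\label{eq:edge}
  \E\, f(y_i)f'(y'_j)\min\{|g(y_i,y'_j)|,R\}^m
  \leq b_m\,\E f\,\E f' + o(1).
\end{equation}
To see this, fix $\epsilon > 0$. If $\E f$ or $\E f'$ is less than $\epsilon$,
then the left-hand side is $O(\epsilon)$. If not, then reweighting $\pi$ by
$f$ and by $f'$ gives distributions $\pi_1$ and $\pi_2$ of bounded density.
Let $m' \in \{m,m+1\}$ be even, so that $m' \leq q$. By Lemma~\ref{lem:gram},
\[
  \|g\|_{L^m(\pi_1 \times \pi_2)}
  \leq \big( \|g\|_{L^{m'}(\pi_1 \times \pi_1)}
             \|g\|_{L^{m'}(\pi_2 \times \pi_2)} \big)^{1/2}
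  \leq N_{m'} + o(1) \leq \sigma\sqrt{2m} + o(1).
\]
Letting $\epsilon \to 0$ proves~\eqref{eq:edge}, and hence~\eqref{eq:grid}.

For all $z > 0$, we have $\sum_{m \geq 0} b_mz^m/m! \leq e^{C\sigma^2z^2}$.
For $\sigma z \leq 1$, this holds because there is no linear term. For
$\sigma z \geq 1$, it holds because the term of degree $m \geq 2$ is at most
$(\sqrt{2}\,e\sigma z/\sqrt{m})^m \leq 2^{-m}e^{C\sigma^2z^2}$.
By~\eqref{eq:grid} and the multinomial theorem, with
$z = \sqrt{q}/(s\sigma)$, we obtain
\[
  \limsup \E\langle Y,Y' \rangle^q
  \leq q!\,z^{-q}e^{Cs^2\sigma^2z^2} \leq (Cs\sigma\sqrt{q})^q.
\]
Finally, apply Lemma~\ref{lem:gram} to $\phi_y$ and $Y$. Together
with~\eqref{eq:star}, it gives
\[
  N_K \geq N_q \geq \frac{s^2\sigma^2k}{Cs\sigma\sqrt{q}}
  = \frac{\sigma\sqrt{q}}{C}.
\]
Since $q > K/2$, the proof is complete. \qed

\end{document}
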